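\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\calL}{\mathcal L}
\newcommand{\bN}{\mathbb N}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bV}{\mathbb V}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\vc}{vc}
\DeclareMathOperator{\dprk}{dp}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\st}{st}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{question}{Question}

\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\begin{document}

\title[VC Density and dp-Rank]{Vapnik-Chervonenkis Density and dp-Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

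\begin{abstract}
We prove that in a theory without the independence property, the dual VC~density of a formula is at most the dp-rank of its object variables. This determines the VC~density function of every theory, and gives the optimal bound for the $p$-adic numbers and for all $P$-minimal, $C$-minimal and VC-minimal theories.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent
In a theory without the independence property (an NIP theory), the number of $\ph$-types over a finite set is bounded by a polynomial in the size of that set. Aschenbrenner, Dolich, Haskell, Macpherson and Starchenko \cite{ADHMS} asked when the exponent can be bounded in terms of the number $m$ of object variables alone. They obtained the optimal exponent $m$ for weakly o-minimal theories. For the $p$-adic numbers they obtained $2m-1$, and left open whether this can be improved.

In this paper we lower $2m-1$ to $m$. The proof uses no cell decomposition and no algebra of valued fields. In any theory the dp-rank gives an easy lower bound for the best uniform exponent, and we show that this lower bound is always the true value.

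\subsection{VC density and dp-rank}
Let $T$ be a complete $\calL$-theory with infinite models, and let $\ph(x;y)$ be a partitioned formula. If $B$ is a finite set of $y$-tuples and $X$ is a type-definable set of $x$-tuples, then $S^\ph_X(B)$ denotes the set of complete $\ph$-types over $B$ realized in $X$. When $X$ consists of all $x$-tuples, the infimum of the $r>0$ with $\abs{S^\ph_X(B)}=O(\abs B^r)$ is the \emph{dual VC~density} $\vc^*(\ph)$. Exchanging the roles of $x$ and $y$ gives the \emph{VC~density} $\vc(\ph)$. The \emph{VC~density function} of a one-sorted theory $T$ is
$$\vc^T(m)=\sup\{\vc^*(\ph):\abs x=m\}=\sup\{\vc(\ph):\abs y=m\}.$$

An \emph{ICT pattern of depth $r$ in $X$} consists of formulas $\ph_1,\dots,\ph_r$ and infinite sequences of parameters $(y_i(l))_l$, for $i=1,\dots,r$, such that for every tuple $\eta=(\eta_1,\dots,\eta_r)$ of indices some $a\in X$ satisfies
$$\ph_i(a;y_i(l))\quad\Longleftrightarrow\quad l=\eta_i\qquad\text{for all $i$ and $l$.}$$
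We say that such an $a$ \emph{realizes the path $\eta$.} The \emph{dp-rank} $\dprk(X)\in\bN\cup\{\infty\}$ is the supremum of the depths of ICT patterns in $X$. We write $\dprk(T)$ for the dp-rank of the home sort, and $T$ is \emph{dp-minimal} if $\dprk(T)=1$.

\subsection{Earlier work}
Besides the bounds already mentioned, \cite{ADHMS} contains the bound $2m-1$ for $P$-minimal theories with definable Skolem functions, and $2m$ for algebraically closed valued fields of residue characteristic~$0$. Its sequel \cite{ADHMS2} treats certain stable theories of finite rank. Basu and Patel \cite{BP} obtained the optimal bound $m$ for all algebraically closed valued fields. Guingona \cite{Guingona} proved $\vc^T(2)=2$ for VC-minimal $T$, and Bobkov \cite{Bobkov} found the optimal bounds for trees and for an additive reduct of $\bQ_p$. Recently Dreier, M\"ahlmann, McCarty, Pilipczuk and Toru\'nczyk \cite{DMMPT} showed that the edge relation has VC~density at most~$1$ in every monadically dependent class of graphs.

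Kaplan, Onshuus and Usvyatsov \cite{KOU} proved that dp-rank is subadditive and raised the problem of comparing it with VC~density. By their work and that of Guingona and Hill \cite{GH}, the two agree if types are counted only over indiscernible sequences. Whether they agree for arbitrary finite sets is Open Question~1.1 of \cite{Guingona}. As far as we know, it was open even whether $\vc^T(1)=1$ for all dp-minimal $T$.

\subsection{Main results}
Our main theorem answers this question for NIP theories.

\begin{theorem}\label{thm:main}
Suppose $T$ is NIP, and let $X$ be a type-definable set with $\dprk(X)\leq n$. For every formula $\ph(x;y)$ and every $\eps>0$ there is a constant $C$ such that
$$\abs{S^\ph_X(B)}\leq C\,\abs B^{\,n+\eps}\qquad\text{for all finite non-empty $B$.}$$
\end{theorem}

The $\eps$ cannot be omitted, even for stable dp-minimal theories (Example~\ref{ex:sharp}). The proof gives no effective value for $C$.

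\begin{theorem}\label{thm:function}
For every complete one-sorted theory $T$ with infinite models,
$$\vc^T(m)=m\cdot\dprk(T)\qquad\text{for all $m\geq1$.}$$
\end{theorem}

In particular $\vc^T(m)=m\cdot\vc^T(1)$. This answers the question in \cite[Section~3.2]{ADHMS} whether finiteness of $\vc^T(1)$ implies finiteness of every $\vc^T(m)$. For the $p$-adics we obtain the optimal form of \cite[Theorem~1.2]{ADHMS}, with no assumption on Skolem functions.

\begin{theorem}\label{thm:padic}
Let $T$ be the theory of $\bQ_p$, or more generally any $P$-minimal, $C$-minimal or VC-minimal theory. Then every formula $\ph(x;y)$ has VC~density at most $\abs y$ in $T$.
\end{theorem}

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects the facts that we quote. Section~\ref{sec:ind} is about indiscernible sequences and involves no counting. Its purpose is Proposition~\ref{prop:move}, which supplies new rows for ICT patterns.

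In Sections~\ref{sec:gal}--\ref{sec:ict} we suppose that Theorem~\ref{thm:main} fails. Section~\ref{sec:gal} produces a family of $k$-tuples of parameters, with $k>n$, in which each coordinate can be changed in many ways while the others stay fixed. Each tuple determines $k$ small definable sets with a common point. We arrange that a walk which changes one coordinate at a time loses information at a geometric rate. In Section~\ref{sec:mix} we use $\dprk(X)\leq n$ to deduce that after a bounded number of steps no formula relates the two ends of the walk. In Section~\ref{sec:ict} we examine the step at which the last relation is lost, and use it to trade one coordinate for one row of an ICT pattern. After $k$ trades the pattern has depth $k$, a contradiction. Section~\ref{sec:app} deduces Theorems~\ref{thm:function} and~\ref{thm:padic}.

\subsection{Notations and conventions}
We put $[k]=\{1,\dots,k\}$, and we write unions of parameter sets by juxtaposition. Until the end of Section~\ref{sec:ict}, $T$ is NIP and $X$ is type-definable with $\dprk(X)\leq n$.

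We may assume that $\calL$ is countable and that $X$ is defined without parameters. Indeed, first name the parameters. For each choice of $n+1$ formulas, a finite part of the type defining $X$ already excludes an ICT pattern with those formulas. So we can pass to a countable sublanguage containing $\ph$ and to a countable part of the type, keeping $\dprk(X)\leq n$.

\section{Preliminaries}\label{sec:prelim}

\noindent
We first state the results on NIP theories and VC~classes that we use. We then recall coarse pseudofinite dimension and prove three short lemmas about it.

\subsection{NIP theories}
We use freely the bound on the alternation of a formula along an indiscernible sequence; see \cite{Guide}. We also need the following.
\begin{itemize}
\item[(N1)] If $n+1$ sequences are mutually indiscernible over a set $C$ and $a\in X$, then one of them is indiscernible over $Ca$ \cite[Chapter~4]{Guide}.
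\item[(N2)] Given a model $M$ and possibly infinite tuples $b$, $c$, there is $c'\equiv_M c$ such that both $\tp(c'/Mb)$ and $\tp(b/Mc')$ extend to global $M$-invariant types. This is the existence of strictly invariant extensions \cite{CK}, together with the equivalence of non-forking and invariance over models.
\end{itemize}

\subsection{VC classes}
For each formula $\chi(x;z)$ there is an integer $d\geq2$ with the following properties. Here $\mu$ is any finitely supported probability measure on $x$-tuples, and $0<\eps\leq\frac12$.
\begin{itemize}
\item[(V1)] There are at most $(\abs R+1)^d$ complete $\chi$-types over a finite set $R$ (the Sauer-Shelah Lemma).
\item[(V2)] There is a set $R$ of at most $\eps^{-d}$ parameters such that every instance of $\chi$ differs from an instance over $R$ by a set of measure at most $\eps$ \cite{Haussler}.
\item[(V3)] There is a list of $K$ points, with $K$ depending only on $\chi$ and $\eps$, on which the frequency of every instance of $\chi$ is within $\eps$ of its measure \cite{VC}.
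\item[(V4)] Every finite set $G$ of parameters can be linearly ordered so that, for every $a$, the truth value of $\chi(a;z)$ changes at most $d\abs G^{1-1/d}$ times along $G$ \cite{CW}.
\end{itemize}
We also use a theorem of Erd\H{o}s \cite{Erdos}: for fixed $r$ and $s$ and large $L$, every subset of $[L]^r$ of density at least $\frac13$ contains a product of $r$ sets of size $s$.

\subsection{Coarse dimension}\label{sec:coarse}
Let $\bV$ be an ultrapower of $(V_\alpha,\in,\prec)$ by a non-principal ultrafilter on $\bN$, where $\alpha$ is a large limit ordinal and $\prec$ is a well-ordering. Then $\bV$ is $\aleph_1$-saturated and has definable Skolem functions. We name by constants an internal model $M$ of $T$ and a nonstandard integer $t$. Here and in Sections~\ref{sec:gal}--\ref{sec:ict}, parameter sets are countable subsets of $\bV$, and $\tp$, $\equiv$ and $\dcl$ refer to $\bV$. The letters $\ph$, $\chi$, $\psi$ still denote $\calL$-formulas, evaluated in $M$.

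For a hyperfinite set $G$ put $\delta(G)=\st(\log\abs G/\log t)$, and let
$$\delta(c/C)=\inf\{\delta(G):\text{$G\in\dcl(C)$ is hyperfinite and $c\in G$}\}.$$
We apply this only where it is finite. The following facts are standard; see \cite{Hrushovski} or \cite[Section~2]{BB}.
\begin{itemize}
\item[(D1)] $\delta(ce/C)=\delta(c/Ce)+\delta(e/C)$.
\item[(D2)] A partial type over $C$ has a realization $c$ for which $\delta(c/C)$ is the infimum of the dimensions of its finite conjunctions. In particular, a complete type extends to any larger parameter set without loss of dimension.
\item[(D3)] For real $\beta$, the condition $\delta(c/Ce)\geq\beta$ is type-definable in $(c,e)$ over $C$.
\end{itemize}
By saturation, a complete type $q$ has an internal set of realizations of dimension $\delta(q)$. Put
$$I(Z;c/C)=\delta(c/C)-\delta(c/CZ).$$
By (D1) this is symmetric in $Z$ and $c$ when both are finite tuples of finite dimension. We say that $c$ is \emph{free from $Z$ over $C$} if $I(Z;c/C)=0$. In that case $c$ is also free from $Z$ over $CC'$, for every $C'\subseteq\dcl(Cc)$. A family is \emph{free} over $C$ if each member is free from the others over $C$.

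\begin{lemma}\label{lem:box}
If $v_1,\dots,v_m$ is free over $C$, then there is a family $(v_j(l))_{j\in[m],\,l\in\bN}$, free over $C$, with $v_1(\eta_1)\dots v_m(\eta_m)\equiv_C v_1\dots v_m$ for all $\eta\in\bN^m$.
\end{lemma}
\begin{proof}
For $j=1,\dots,m$ in turn, replace $v_j$ by a sequence of realizations of its type over $C$ and all the other elements present, free over that set.
\end{proof}

\begin{lemma}\label{lem:large}
Let $(u(l))_{l\in\bN}$ be realizations of a complete type $q$ over $C$ which are free over $C$, and let $b\in\dcl(C)$ be a function. If $\chi(b(u(l)),e)$ holds for all $l$, then $\chi(b(u),e)$ holds for some $u\models q$ which is free from $e$ over $C$.
\end{lemma}
\begin{proof}
Otherwise (D2) gives a set $G\in\dcl(C)$ in $q$ and a rational $\beta<\delta(q)$ such that $\abs{\{u\in G:\chi(b(u),e)\}}\leq t^\beta$. For finite $S\subseteq\bN$, let $e_S$ be the $\prec$-least tuple which satisfies this inequality and satisfies $\chi(b(u(l)),e_S)$ for all $l\in S$. If $l\notin S$, then $u(l)$ is free from $e_S$ over $C$, so $\chi(b(u(l)),e_S)$ fails. This contradicts NIP.
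\end{proof}

\begin{lemma}\label{lem:function}
Let $\delta(u/N)<\infty$ and $z\in\bV$. There is an internal function $f$ such that, for every $C\subseteq\dcl(Nu)$,
$$\delta(u/NCf)=\delta(u/NC),\qquad \delta(u/NCf\,f(u))=\delta(u/NCz).$$
\end{lemma}
\begin{proof}
Put $\beta=\delta(u/Nz)$. It suffices to find $f$ such that $u$ is free from $f$ over $N$, $u\,f(u)\equiv_N uz$, and the range of $f$ has dimension at most $\delta(u/N)-\beta$. For then $\delta(u/Nf\,f(u))\geq\beta$, so $u$ is free from $f$ over $Nf(u)$ as well.

By saturation we need only satisfy finitely many of these conditions. Let $\vartheta\in\tp(uz/N)$, let $\gamma>0$, and choose $G\in\dcl(N)$ with $u\in G$ and $\delta(G)\leq\delta(u/N)+\gamma$. Fix a rational $\beta'\in(\beta-\gamma,\beta)$. For as long as possible, choose the $\prec$-least $z'$ such that $\vartheta(\cdot,z')$ covers at least $t^{\beta'}$ elements of $G$ not yet covered, and let $f$ send these elements to $z'$. Then $f\in\dcl(N)$, and its range has at most $\abs Gt^{-\beta'}$ elements. Fewer than $t^{\beta'}$ uncovered elements satisfy $\vartheta(\cdot,z)$. Since $\delta(u/Nz)>\beta'$, the element $u$ is covered, and $\vartheta(u,f(u))$ holds.
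\end{proof}

\section{Independence of Indiscernible Sequences}\label{sec:ind}

\noindent
In this section we work in a monster model of $T$, and we treat mutual indiscernibility as an independence relation. This point of view goes back to Shelah \cite{Shelah} and Simon \cite{Distal}. After establishing the rules that we need, we prove Proposition~\ref{prop:move}.

\subsection{Configurations}
A \emph{configuration} is an indiscernible sequence of countable tuples indexed by $\bQ$. Selecting the same coordinates in every term gives a \emph{column} $Y=(Y(l))_{l\in\bQ}$. Several columns taken together form a column. An \emph{extension} of a configuration $P$ is a configuration which has $P$ as a column. The restriction of a configuration to an open interval is again a configuration.

A family of columns is \emph{independent} if its members are mutually indiscernible. For two columns we write $Y\perp Z$. Put $\Omega=(-1,1)\cap\bQ$, and call the terms with index outside $\Omega$ \emph{outer}. A formula $\chi$, in finitely many specified coordinates, \emph{witnesses} $Y\not\perp Z$ if there are a tuple $c$ from the outer terms and a sign such that, for $l,l'\in\Omega$,
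$$\chi(Y(l),Z(l'),c)\quad\text{holds if $l'=l$, and fails if $l'-l$ has the given sign.}$$

\begin{lemma}\label{lem:rules}
The following hold for the columns of a configuration.
\begin{enumerate}
\item If $Y\not\perp Z$, then some formula witnesses this, with $c$ taken from $YZ$. In particular, $Y\perp Z$ as soon as $Y$ is indiscernible over $Z$.
\item If $Y\perp Z$ and $YZ$ is indiscernible over a set $C$, then $Y$ and $Z$ are mutually indiscernible over $C$.
\item If the families $(Y_i)$ and $(Z_j)$ are each independent and $(Y_i)_i\perp(Z_j)_j$, then their union is independent.
\item Let $(Z_j)$ be independent. A given formula witnesses $Y\not\perp Z_j$ for only finitely many $j$. If the terms of $Y$ lie in $X$, then $Y\not\perp Z_j$ for at most $n$ values of $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $YZ$ is indiscernible over $C$. The truth value of a formula over $C$ in terms of $Y$ and $Z$ depends only on how the two tuples of indices are interleaved. Any two interleavings are connected by moves that shift an index of $Z$ slightly off an equal index of $Y$, and by inverses of such moves. If $Y$ and $Z$ are not mutually indiscernible over $C$, then some move changes a truth value. Placing the index concerned at $0$ and all other indices outside $\Omega$, we get $\chi$ and $c$ as above, with $c$ now allowed to meet $C$. For $C=\emptyset$ this proves (1).

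For (2), suppose that such $\chi$ and $c$ exist although $Y\perp Z$. Take $l_1<\dots<l_m$ in $\Omega$. Given $S\subseteq[m]$, put $l_j'=l_j$ for $j\in S$, and otherwise let $l'_j$ be a small shift of $l_j$ in the given direction. The sequences of pairs $(Y(l_j),Z(l'_j))_j$ and $(Y(l_j),Z(l_j))_j$ have the same type. So $\chi$ shatters the latter, contradicting NIP. Part (3) follows from (2).

In (4), the $Z_j$ restricted to $\Omega$ are mutually indiscernible over the outer terms, by~(2). If $Y\not\perp Z_j$, then this restriction of $Z_j$ is not indiscernible over $Y(0)$ and the outer terms, so (N1) gives the second assertion. If $\chi$ is a witness for several $j$, with parameters $c_j$, then shifting the $Z_j$ separately shows that every pattern of truth values of the formulas $\chi(x,Z_j(0),c_j)$ is realized. So NIP gives the first assertion.
\end{proof}

We use (3) from now on without comment.

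\subsection{Amalgamation}
The first part of the next proof is a maximal alternation argument, similar in spirit to the strong base change lemma of \cite{Distal}.

\begin{lemma}\label{lem:amalgam}
Let $P_0,P_1,\dots$ be finitely or countably many extensions of $Z$. After moving each $P_j$ by an automorphism fixing $Z$, we can arrange that they form a single configuration with this property: every column $F$ of $P_j$ with $F\perp Z$ satisfies $F\perp(P_i)_{i\neq j}$.
\end{lemma}
\begin{proof}
Fix a countable model $M_0\supseteq Z$, and let $P$ be one of the $P_j$. We claim that there is $M_0'\equiv_Z M_0$ over which every column $F$ of $P$ with $F\perp Z$ is indiscernible.

By compactness, we need only consider one formula $\vartheta_0(w)\in\tp(M_0/Z)$, finitely many such columns $F_1,\dots,F_s$, formulas $\chi_1,\dots,\chi_s$, and a bounded interval $\Omega_0$ containing the indices that occur in $\vartheta_0$. Say that $w$ \emph{breaks} an interval for $j$ if $\chi_j(w,\cdot)$ is not constant on the increasing tuples from $F_j$ with indices in that interval. We want $w\models\vartheta_0$ which breaks $\Omega_0$ for no $j$.

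Choose open intervals $\Omega_0<\Omega_s<\dots<\Omega_1$. Suppose $\vartheta_{j-1}$ is a consistent formula whose parameters are terms of $Z$ indexed in $\Omega_0$ and terms of $P$ indexed in $\Omega_1,\dots,\Omega_{j-1}$. By Lemma~\ref{lem:rules}(2), the restriction of $F_j$ to $(-\infty,\sup\Omega_j)$ is indiscernible over these parameters. By NIP there is a largest number of disjoint subintervals of this segment that a realization of $\vartheta_{j-1}$ can break for $j$. By indiscernibility this number is attained inside $\Omega_j$. Let $\vartheta_j$ be the conjunction of $\vartheta_{j-1}$ with a formula recording those breaks. By maximality, no realization of $\vartheta_j$ breaks $\Omega_0$ for $j$. Any realization of $\vartheta_s$ proves the claim.

Moving each $P_j$ over $Z$, we may assume $M'_0=M_0$ for all $j$. By (N2), we can then move the $P_j$ successively over $M_0$ so that $\tp(P_j/M_0P_{<j})$ and $\tp(P_{<j}/M_0P_j)$ have $M_0$-invariant extensions. A column of $P_j$ which is indiscernible over $M_0$ is then indiscernible over $M_0P_{<j}$, and it remains indiscernible as we add $P_{j+1},P_{j+2},\dots$ to the base. Finally, extract an indiscernible sequence from $(P_0(l)P_1(l)\dots)_{l\in\bQ}$ by Ramsey's Theorem. This preserves the types of the $P_j$ and the indiscernibility just obtained. Now apply Lemma~\ref{lem:rules}(1).
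\end{proof}

To \emph{amalgamate over $Z$} will always mean to apply this lemma.

\subsection{Moving rows}
For the next statement it helps to picture $\ell$ as a plane curve, the $p^\sigma$ as generic points on it, and $D$ as a generic line through $p^0$.

\begin{proposition}\label{prop:move}
Let $P=(\ell,p^0,p^1,\dots)$ be a configuration in which all $p^\sigma(l)$ lie in $X$. Call $(p^\sigma(l))_{\sigma\in\bN}$ the row at $l$. Suppose that
\begin{itemize}
\item[(R)] each row is indiscernible over $\ell$ and the other rows;
\item[(M)] for all $\sigma<\tau$, some extension of $P$ has a column $z^{\sigma\tau}$ with $z^{\sigma\tau}\perp p^\sigma$ and $z^{\sigma\tau}\not\perp p^\tau$.
\end{itemize}
Then some extension of $P$ has a column $D$ with $D\perp\ell$ and $D\not\perp p^0$.
\end{proposition}

Step~1 below is modeled on the use of domination in the construction of types of weight one (cf.~\cite{Hyttinen}). The way circuits are enlarged in Step~3 was used for forking in simple theories by Tong \cite{Tong}.

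\begin{proof}
Suppose not. By (R), all the configurations $(\ell,p^\sigma)$ have the same type, and any extension of $(\ell,p^0)$ can be amalgamated with $P$. So in every extension of $(\ell,p^\sigma)$ we have
\begin{equation}\label{eq:dom}
D\perp\ell\quad\Longrightarrow\quad D\perp p^\sigma.
\end{equation}
We shall find a point of $X$ which breaks $n+1$ mutually indiscernible rows.

\step{Step 1: a maximal family.}
Write $p=p^0$. Let $w$ be maximal such that some extension $Q=(p,Z_1,\dots,Z_w)$ of $p$ has independent columns $Z_1,\dots,Z_w$ with $Z_i\not\perp p$ for all $i$. By (M) and Lemma~\ref{lem:rules}(4) we have $1\leq w\leq n$. We claim that $Q$ can be chosen, together with subcolumns $K_i$ of $Z_i$ satisfying $K_i\perp p$, so that in every extension of $Q$ and for every $i$:
\begin{equation}\label{eq:fat}
\text{if $D\perp pK_i$ and $Z_iD\perp(Z_j)_{j\neq i}$, then $D\perp Z_i$.}
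\end{equation}
Start with empty $K_i$. If $D$ violates \eqref{eq:fat}, we may take $D$ to have finitely many coordinates, and we add it to both $K_i$ and $Z_i$. This preserves the other requirements. Take unions at limit stages. Suppose the process runs for $\omega_1$ steps. Each column added is dependent on some $Z_i$, as witnessed by a formula in finitely many coordinates already present. By Fodor's Lemma, the index $i$, the formula and these coordinates are the same at infinitely many steps. The columns added at those steps are independent, contradicting Lemma~\ref{lem:rules}(4). This proves the claim.

\step{Step 2: a circuit.}
Start with an extension of $P$ containing all the $z^{\sigma\tau}$. For $\sigma=0,1,\dots$ in turn, amalgamate the current configuration over $p^\sigma$ with a copy $Q^\sigma$ of $Q$. Then $K_i^\sigma$ is independent from the previous configuration, and each previous column which is independent from $p^\sigma$ is independent from $Q^\sigma$.

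Let $\sigma<\tau$. The columns $z^{\sigma\tau},Z^\sigma_1,\dots,Z^\sigma_w$ are independent. By maximality of $w$, we have $Z_i^\sigma\perp p^\tau$ for some $i$, and hence $Z_i^\sigma\perp Q^\tau$. By Ramsey's Theorem a single $i$ works for all $\sigma<\tau$ in some infinite set $\Sigma$. Write $Y=Z_i$, $C=K_i$ and $Z'=(Z_j)_{j\neq i}$.

The columns $Y^\sigma$, for $\sigma\in\Sigma$, are pairwise independent. They are not independent. For otherwise, by Lemma~\ref{lem:rules}(1) and~(4), a limit of the types of $(\ell,p^\sigma,Y^\sigma)$ along a non-principal ultrafilter on $\Sigma$ would have $Y\perp\ell$. It would also have $Y\not\perp p$, contradicting \eqref{eq:dom}.

A \emph{circuit} is a finite dependent family of columns all of whose proper subfamilies are independent. We allow a member of a circuit to be \emph{marked} if it is a copy of $Y$ and if replacing it by its subcolumn $C$ makes the family independent. A minimal dependent subfamily of $(Y^\sigma)_{\sigma\in\Sigma}$ is a circuit with at least three members. We mark its last member.

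Now fix $\sigma<\tau$ in $\Sigma$. A \emph{block} is a copy of $(P,Q^\sigma)$. In a block we write $p=p^\sigma$ and $p'=p^\tau$, and we drop the other superscripts. Thus
\begin{equation}\label{eq:block}
p'\perp Y,\qquad Z'\perp Y,\qquad C\perp P.
\end{equation}

\step{Step 3: a long circuit.}
Consider a circuit with $e$ marked members and at least two unmarked members. Let $Z$ be an unmarked member, and let $H$ consist of all the other members, so $H\not\perp Z$. Amalgamate infinitely many copies of $ZH$ over $Z$. By Lemma~\ref{lem:rules}(4) the copies of $H$ are not independent. Let $H_1,\dots,H_s$ be a minimal dependent family among them, so $s\geq2$.

The members of $H_1,\dots,H_s$ together form a dependent family. Suppose we delete a member of $H_j$, or replace a marked member of $H_j$ by its subcolumn $C$. The resulting part of $H_j$ is an independent family which is independent from $Z$, and hence from the other $H_i$. So the whole family becomes independent. Thus we have a circuit with $se\geq2e$ marked members and at least two unmarked members.

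By iteration we obtain a circuit with marked members $Y_0,\dots,Y_{n+1}$, whose distinguished subcolumns we call $C_0,\dots,C_{n+1}$. Let $E$ be the column formed by its remaining members.

\step{Step 4: attaching blocks.}
For $j=0,\dots,n+1$ in turn, amalgamate the current configuration over $Y_j$ with a block, whose columns we give the subscript $j$. By \emph{slot $j$} we mean this block once it has been attached, and $Y_j$ before that. We claim that at all times:
\begin{itemize}
\item[(a)] for each $i$, the family consisting of $E$, the slots other than $i$, the column $C_i$, and $p_i'$ (if block $i$ has been attached) is independent;
\item[(b)] the family obtained from $E,Y_0,\dots,Y_{n+1}$ by replacing $Y_i$ with the two columns $p_i$, $C_i$, for each attached block $i$, is dependent.
\end{itemize}
Both hold at the start. Consider the attachment of block $j$. For $i\neq j$, the columns in (a) other than slot $j$ are jointly independent from $Y_j$, hence from the new block. By \eqref{eq:block}, each of $p_j'$ and $Z_j'$ is independent from the whole previous configuration. In particular (a) persists for $i=j$. For (b), let $D$ consist of the members of the old family other than $Y_j$. We have $Y_jD\perp Z_j'$. If the new family were independent, then $D\perp p_jC_j$, so $D\perp Y_j$ by \eqref{eq:fat}, and the old family would be independent. This proves the claim.

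At the end put $E'=EC_0\dots C_{n+1}$. By (a) and \eqref{eq:block}, for every $i$,
\begin{equation}\label{eq:slots}
E,\ C_0,\dots,C_{n+1},\ p_i',\ \text{and the $P_j$ with $j\neq i$, are independent.}
\end{equation}
For $j\in[n+1]$ let $D_j$ consist of $E'$, $p_0$, and the $\ell_i$ with $i\neq0,j$. By \eqref{eq:dom}, the family in (b) stays dependent when we replace $p_i$ by $\ell_i$ for these $i$, one at a time. Together with \eqref{eq:slots} this gives
\begin{equation}\label{eq:distinguish}
D_j\not\perp p_j,\qquad D_j\perp p_j'.
\end{equation}

\step{Step 5: the contradiction.}
We first note a consequence of (R):
\begin{itemize}
\item[(R$'$)] if the restriction of $P$ to an open interval is indiscernible over a set $S$, then for each $l$ in that interval, the row at $l$ is indiscernible over $S\ell(l)$.
\end{itemize}
Otherwise one formula over $S$ would hold of $\ell(l)$ with one increasing tuple from the row at $l$ and fail with another, for every $l$ in the interval. By (R) we may choose between the two tuples independently for different $l$ without changing the type over $\emptyset$. So the formula would have the independence property.

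Let $S$ consist of all outer terms, of $E'(0)$, and of $\ell_1(0),\dots,\ell_{n+1}(0)$. By \eqref{eq:slots} for $i=0$, Lemma~\ref{lem:rules}(2) and (R$'$), the rows at $0$ of $P_1,\dots,P_{n+1}$ are mutually indiscernible over $S$.

Fix $j\in[n+1]$. By \eqref{eq:distinguish} there are $\chi$, an outer tuple $c$, and $l\in\{\pm\frac12\}$ such that the formula $\chi(D_j(0),\cdot,c)$ holds of $p_j(0)$ and fails of $p_j(l)$. By (R$'$), applied to a small interval around $l$, it fails of $p_j'(l)$. Since $D_j\perp p_j'$, it fails of $p_j'(0)$, by Lemma~\ref{lem:rules}(2). So the row at $0$ of $P_j$ is not indiscernible over $Sp_0(0)$. As $p_0(0)\in X$, this contradicts (N1).
\end{proof}

\section{From Types to Galleries}\label{sec:gal}

\noindent
From here to the end of Section~\ref{sec:ict} we suppose that Theorem~\ref{thm:main} fails for $\ph$ and $\eps$. Then there are arbitrarily large finite sets $B$ with $\abs{S^\ph_X(B)}\geq\abs B^{n+\eps}$. In the setting of Section~\ref{sec:coarse} we obtain a hyperfinite set $B$ of parameters, with $\abs B=t$, and an internal set $F\subseteq\{0,1\}^B$ of at least $t^{n+\eps}$ traces of elements of $X$. Fix an internal linear ordering $<$ of $B$, and name these objects by constants. From now on $X$ denotes its set of points in $M$.

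\subsection{Standard monomials}
The following argument uses the connection between standard monomials and shattering found in \cite{ARS}. We write $u_{-i}$ for the tuple $u$ without its $i$th coordinate.

\begin{lemma}\label{lem:monomials}
There are $k>n$ and $u\in B^k$ such that $\delta(u/u_{-i})>0$ for all $i\in[k]$, and such that the following holds. Whenever $w_i\in B$ and $w_i<u_i$ for all $i$, some $a\in X$ satisfies $\ph(a;u_i)\not\leftrightarrow\ph(a;w_i)$ for all $i$.
\end{lemma}
\begin{proof}
We argue internally. Order the monomials in variables $\xi_b$, for $b\in B$, by a degree-lexicographic order in which $\xi_b<\xi_{b'}$ whenever $b<b'$. A monomial is \emph{standard} if, as a real function on $F$, it is not a linear combination of smaller monomials. The standard monomials form a basis of $\bR^F$. They are square-free, and divisors of standard monomials are standard.

A polynomial whose leading monomial is standard does not vanish identically on~$F$. If $\prod_i\xi_{u_i}$ is standard, this applies to $\prod_i(\xi_{u_i}-\xi_{w_i})$, and gives the last assertion of the lemma. It also applies to $\prod_i(\xi_{u_i}-c_i)$ for all $c_i\in\{0,1\}$, so the $u_i$ are shattered. By NIP, the degrees of standard monomials therefore have a bound in $\bN$.

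There are $\abs F$ standard monomials, so one of them is given by a tuple of dimension at least $n+\eps$. Let $u$ be a minimal subtuple of the same dimension. Then $\delta(u/u_{-i})>0$ for all $i$. Each coordinate has dimension at most $1$, so $u$ has more than $n$ coordinates.
\end{proof}

\subsection{An extremal choice of parameters}
Fix $k$ and $u$ as in Lemma~\ref{lem:monomials}. The next result plays the part of an expander decomposition. For a set $\pi$ of functions, $\pi(u)$ denotes the family of their values at $u$.

\begin{proposition}\label{prop:extremal}
There are a parameter set $N_0$, a real $\kappa\in(0,1)$, and sets of functions $N_0\supseteq\pi_1\supseteq\dots\supseteq\pi_k$ with the following properties. Let $\rho_i(u)$ consist of $u_{-i}$ and $\pi_i(u)$. Then $\pi_k(u)\subseteq N_0$, the numbers $d_i:=\delta(u/N_0\rho_i(u))$ are positive, and for all $j\in[k]$ and all parameter sets $Z$,
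\begin{equation}\label{eq:expansion}
\sum_{i\leq j}I(Z;u/N_0\rho_i(u))\ \geq\ \kappa\,I(Z;u/N_0\pi_j(u)).
\end{equation}
\end{proposition}
\begin{proof}
Choose $\kappa$ with $\kappa k\,\delta(u/\emptyset)<\min_i\delta(u/u_{-i})$. To a parameter set $N$ and sets of functions $N\supseteq\pi_1\supseteq\dots\supseteq\pi_k$ we attach the numbers
\begin{align*}
\Phi&=\sum_i\delta(u/N\rho_i(u))-\kappa\sum_i\delta(u/N\pi_i(u)),\\
e(j,z)&=\kappa\,I(z;u/N\pi_j(u))-\sum_{i\leq j}I(z;u/N\rho_i(u)).
\end{align*}
Given $j$ and $z$, take $f$ from Lemma~\ref{lem:function}, and add it to $N$ and to $\pi_1,\dots,\pi_j$. This raises $\Phi$ by at least $e(j,z)$.

Start with empty sets and repeat this operation $\omega$ times. Each time, choose $(j,z)$ so that $e(j,z)$ is at least half of its supremum, which is non-negative. Since $\Phi$ is bounded, these suprema tend to $0$. Dimension is continuous along increasing unions of parameter sets. Hence in the limit $e(j,z)\leq0$ for all $j$ and $z$. By continuity again, the same holds with a countable set in place of $z$.

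As $\Phi$ has not decreased, its first sum has dropped by at most $\kappa k\,\delta(u/\emptyset)$. No term of that sum has increased, so every term is still positive. Finally put $N_0=N\pi_k(u)$. This changes none of the quantities involved.
\end{proof}

Let $q=\tp(u/N_0)$. By saturation, \eqref{eq:expansion} holds for every realization of $q$. From now on all sets called $N$ contain $N_0$.

\subsection{Galleries}
Let $W=i_1\dots i_s$ be a word in the alphabet $[k]$, and put $d_W=\sum_j d_{i_j}$. A \emph{$W$-gallery} is a tuple $g=(u^0,\dots,u^s)$ of realizations of $q$ with
$$\rho_{i_j}(u^{j-1})=\rho_{i_j}(u^j)\qquad\text{for $j\in[s]$.}$$
We write $g^-=u^0$ and $g^+=u^s$. We always have $\delta(g/N)\leq\delta(q)+d_W$, and we call $g$ \emph{generic over $N$} if equality holds. This includes the case $s=0$ of a single realization of $q$. Segments and reversals of generic galleries are generic. By (D2), any $v\models q$ which is generic over $N$ begins a generic $W$-gallery of realizations of $\tp(v/N)$.

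\begin{lemma}\label{lem:contraction}
For every $\theta>0$ there is a word $W$ with the following property. If a $W$-gallery $g$ is generic over $N$ and is free from $Z$ over $Ng^-$, then
$$I(Z;g^+/N)\leq\theta\,I(Z;g^-/N).$$
\end{lemma}
\begin{proof}
Replacing $Z$ by $NZ$, we may assume $N=N_0$. The hypothesis implies that each $u^j$ with $j>0$ has dimension $d_{i_j}$ over $N_0Zu^0\dots u^{j-1}$, and it passes to segments. Put $I_j(v)=I(Z;v/N_0\pi_j(v))$. If $v,v'$ are consecutive terms joined by a letter $i\leq j$, then $\pi_j(v)=\pi_j(v')$, and (D1) gives
\begin{equation}\label{eq:step}
I_j(v')=I_j(v)-I(Z;v/N_0\rho_i(v)).
\end{equation}

We show by induction on $j$ that for every $\theta>0$, some word in the alphabet $[j]$ ensures $I_j(g^+)\leq\theta I_j(g^-)$. The case $j=k$ is the lemma. Let $W'$ be such a word for $j-1$ and $\kappa/2k$; for $j=1$ take the empty word. Suppose that $W'$ leads from $v$ to $v'$, and that the letter $j$ then leads to $v''$. For $i<j$ we have
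$$I(Z;v'/N_0\rho_i(v'))\leq I_{j-1}(v')\leq\frac{\kappa}{2k}I_{j-1}(v)\leq\frac{\kappa}{2k}I_j(v).$$
By \eqref{eq:expansion}, $I(Z;v'/N_0\rho_j(v'))\geq\kappa I_j(v')-\frac\kappa2I_j(v)$. So \eqref{eq:step} gives
$$I_j(v'')\leq(1-\kappa)I_j(v')+\tfrac\kappa2I_j(v)\leq(1-\tfrac\kappa2)I_j(v).$$
A sufficiently high power of the word $W'j$ is as required.
\end{proof}

\subsection{Small sets with a common point}
Let $\psi(x;y,y')$ be the formula $\ph(x;y)\not\leftrightarrow\ph(x;y')$.

\begin{lemma}\label{lem:small}
There are functions $b_1,\dots,b_k\in\dcl(N_0)$, with $b_i(v)$ depending only on $v_i$, such that:
\begin{enumerate}
\item some $a\in X$ satisfies $\psi(a;b_i(u))$ for all $i$;
\item if $a\in X$ and $v\models q$ is generic over $N_0a$, then $\psi(a;b_i(v))$ fails for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $i$, and put $\beta=\delta(u_i/N_0)\geq d_i>0$. Take $d$ as in (V4) for $\ph$, and a rational $\gamma>0$ with
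$$2\gamma+(\beta+\gamma)(1-1/d)<\beta.$$
Choose $G\in\dcl(N_0)$ with $u_i\in G\subseteq B$ and $\delta(G)\leq\beta+\gamma$. Order $G$ as in (V4), and cut it into consecutive segments of length $\lceil t^{2\gamma}\rceil$, the last one possibly shorter. Let $w$ send each element of $G$ to the $<$-least element of its segment. We can take $w\in\dcl(N_0)$.

The range of $w$ has dimension at most $\beta-\gamma$, so $w(u_i)<u_i$. Put $b_i(v)=(v_i,w(v_i))$. Then (1) follows from Lemma~\ref{lem:monomials}. For any $a$, the elements $c\in G$ with $\psi(a;c,w(c))$ lie in at most $d\abs G^{1-1/d}$ segments. So they form a set of dimension less than $\beta$, which gives (2).
\end{proof}

\section{Mixing}\label{sec:mix}

\noindent
Lemma~\ref{lem:contraction} says that information decays along a gallery. In this section we show that information which can be expressed by an $\calL$-formula disappears altogether, after a number of steps that does not depend on the formula.

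Fix, for the rest of the proof, a word $W$ whose \emph{reversal} satisfies Lemma~\ref{lem:contraction} with $\theta=1/(2n+2)$. The sampling in the next proof is a form of dependent random choice.

\begin{lemma}\label{lem:mixing}
Let $g$ be a $W$-gallery which is generic over $N$, and let $f,h\in\dcl(N)$ be functions. Suppose that $a=f(g^+)$ lies in $X$ and satisfies $\chi(a,h(g^-))$. Then $\chi(a,h(v'))$ holds for some $v'\equiv_N g^-$ which is generic over $Na$.
\end{lemma}
\begin{proof}
Write $v=g^-$, and suppose that the conclusion fails. By (D2) there is $\gamma>0$ such that $I(a;v'/N)\geq\gamma$ whenever $v'\equiv_Nv$ and $\chi(a,h(v'))$ holds. Call a parameter set $C$ \emph{admissible} if $g$ is free from $C$ over $Ng^+$, and $C$ contains some $a^*\equiv_Na$ with $\chi(a^*,h(v))$. The set $\{a\}$ is admissible, and every admissible $C$ has $I(C;v/N)\geq\gamma$. We reach a contradiction by constructing, from any admissible $C$, an admissible $C'$ with $I(C';v/N)\leq\frac12I(C;v/N)$.

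Let $\bar v=(v^1,\dots,v^{n+1})$ be realizations of $\tp(v/NC)$ which are free over $NC$. Choose $a'\equiv_{N\bar v}a^*$ free from $C$ over $N\bar v$. Then $a'\in X$, and $\chi(a',h(v^j))$ holds for all $j$.

We claim that $\chi(a',h(v'))$ holds for some $v'\equiv_{NC}v$ which is free from $a'$ over $NC$. Suppose not, and apply Lemma~\ref{lem:box} to $\bar v$ over $NC$. For each $\eta$, choose $a_\eta$ so that $a_\eta$ with the $\eta$th transversal has the type of $a'\bar v$ over $NC$, and so that $a_\eta$ is free from the whole array over $NC$ and that transversal. Every entry outside the transversal is then free from $a_\eta$ over $NC$, so it does not satisfy $\chi(a_\eta,h(\cdot))$. This gives an ICT pattern of depth $n+1$ in $X$, which is impossible. The claim follows.

By (D2) we may take $v'$ free from $\bar va'$ over $NC$. Replacing $\bar va'$ by a tuple of the same type over $NC$, we may assume that $v'=v$, and then that $\bar va'$ is free from $g$ over $NCv$. Now $\bar va'$ is free from $g$ over $NC$. It follows that $g$ is free from $C\bar va'$ over $Ng^+$, so $C'=\bar va'$ is admissible.

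We have $\delta(a'/NC\bar vv)=\delta(a'/NC\bar v)=\delta(a'/N\bar v)$, and so $I(C';v/N)=I(\bar v;v/N)$. Also
$$I(\bar v;g^+/N)\leq\delta(\bar v/N)-\delta(\bar v/NCg^+)\leq(n+1)\,I(C;v/N).$$
By the choice of $W$ we conclude that
$$I(C';v/N)\leq\theta\,I(\bar v;g^+/N)\leq\tfrac12I(C;v/N).\qedhere$$
\end{proof}

For an internal set $G$ of galleries, put $G_v=\{g\in G:g^-=v\}$.

\begin{proposition}\label{prop:mixing}
Let $g_0$ be a $W$-gallery which is generic over $N$, and let $\mathcal F\subseteq\dcl(N)$ be a set of functions with $f(g_0^+)\in X$ for all $f\in\mathcal F$. There are an internal set $G$ of realizations of $\tp(g_0/N)$ and an internal set $U$ such that:
\begin{enumerate}
\item $\delta(U)=\delta(q)$, and $\delta(G_v)=d_W$ for all $v\in U$;
\item for all $f\in\mathcal F$, all $\chi$, and all tuples $z$ from $M$, the proportion of $g\in G_v$ which satisfy $\chi(f(g^+),z)$ is the same for all $v\in U$, up to an infinitesimal.
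\end{enumerate}
\end{proposition}
\begin{proof}
Let $G$ be an internal set of realizations of $\tp(g_0/N)$ of dimension $\delta(q)+d_W$, with the uniform probability measure. Fix $f$, $\chi$, and small rationals $\eps,\gamma>0$. Let $\mu$ and $\mu_v$ be the distributions of $f(g^+)$ on $G$ and on $G_v$. Let $\chi'(x;z,z')$ be $\chi(x,z)\not\leftrightarrow\chi(x,z')$. Among the instances of $\chi'$ of $\mu$-measure at most $t^{-\gamma}$, let $\chi'(x;h(v))$ be one of largest $\mu_v$-measure. We can take $h\in\dcl(NG)$.

We claim that the event $\chi'(f(g^+);h(g^-))$ has infinitesimal probability. Call a point $a$ \emph{heavy} if $\chi'(a;h(g^-))$ holds with probability at least $t^{-\gamma/2}$. By Markov's inequality, the heavy points have $\mu$-measure at most $t^{-\gamma/2}$. So if the claim fails, the event contains a gallery $g$, generic over $NG$, for which $a=f(g^+)$ is not heavy. Lemma~\ref{lem:mixing} and (D2) then give $g'\equiv_{NG}g$, generic over $NGa$, with $\chi'(a;h(g'^-))$. Since $a$ is not heavy, $\delta(g'/NGa)\leq\delta(G)-\gamma/2$. This contradiction proves the claim.

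Hence, outside a set of $v$ of infinitesimal probability, any two instances of $\chi$ at $\mu$-distance at most $t^{-\gamma}$ are at $\mu_v$-distance at most $\eps$. By (V2), there is a set $R$ of at most $t^{d\gamma}$ parameters which approximates all instances of $\chi$ to within $\mu$-distance $t^{-\gamma}$. For each remaining $v$, choose $K$ points for $\mu_v$ as in (V3), and classify $v$ by the $\chi$-types of these points over $R$. By (V1) there are at most $t^{C\gamma}$ classes, where $C$ depends only on $\chi$ and $\eps$. If $v$ and $v'$ lie in the same class, then $\mu_v$ and $\mu_{v'}$ differ by at most $4\eps$ on every instance of $\chi$.

We can do this for finitely many pairs $(f,\chi)$ at once, take the most probable class, and let $\gamma$ be as small as we like. So by saturation there is an internal $U$ which satisfies (2) and for which $\{g\in G:g^-\in U\}$ has dimension $\delta(q)+d_W$. Discard the $v\in U$ for which $\abs{G_v}$ is less than half of its average over $U$. Since $\delta(U)\leq\delta(q)$ and $\delta(G_v)\leq d_W$ for all $v$, we obtain (1).
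\end{proof}

\section{Building an ICT Pattern}\label{sec:ict}

\noindent
In this section we finish the proof of Theorem~\ref{thm:main}. For $J\subseteq[k]$ and $v\models q$ put
$$X_J(v)=\{a\in X:\text{$\psi(a;b_i(v))$ holds for all $i\in J$}\}.$$
Call $J$ \emph{good} if, for some $v\models q$, the set $X_J(v)$ has an ICT pattern of depth $k-\abs J$ such that $v$ is generic over $N_0$ and the parameters of the pattern. The set $[k]$ is good by Lemma~\ref{lem:small}(1). The empty set is not good, since $k>n$. So the following proposition gives the desired contradiction.

\begin{proposition}\label{prop:trade}
Every non-empty good set has a good subset with one element fewer.
\end{proposition}

Fix a non-empty good $J$, and put $r=k-\abs J$. For each $i\in[k]$, fix a set $J_i\subseteq J\setminus\{i\}$ with $\abs J-1$ elements. We show that some $J_i$ is good.

\subsection{Symmetric sets}
The new row of the pattern has to work for all the old paths at once. We ensure this by keeping the old pattern indiscernible over everything that we construct.

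An \emph{array} $A$ consists of tuples $y_i(l)$ from $M$, for $i\in[r]$ and $l\in\bQ$, and of internal functions $f_\eta$, for $\eta\in\bQ^r$. A \emph{reindexing} is an order-preserving change of indices, made separately in each of the $r$ directions. Given $A$, a parameter set $Z$ is \emph{symmetric} if $\tp(A/Z)$ is invariant under reindexing. The product form of Ramsey's Theorem and saturation give the following principle.
\begin{itemize}
\item[(S)] Let $Z$ be symmetric, and let $\Sigma(w)$ be a partial type over $ZA$, in countably many variables, which is closed under reindexing. If $\Sigma$ is finitely satisfiable, then it has a realization $w$ such that $Zw$ is symmetric.
\end{itemize}
The type over $ZA$ of a tuple $w$ with $Zw$ symmetric is closed under reindexing. So are lower bounds on dimension over $ZA$, by (D3).

Since $J$ is good, there are an array $A$ and $u\models q$, generic over $N_0A$, such that each $f_\eta(u)$ lies in $X_J(u)$ and realizes the path $\eta$ of the pattern $(y_i(l))$. (We reuse the letter~$u$.) Indeed, finitely many of these conditions can be met by Skolem functions, which are definable over $N_0$ and the pattern. By Ramsey's Theorem we may also assume that $N_0u$ is symmetric. We fix $A$ from now on.

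If $vz$ is symmetric, then the truth value of $\chi(f_\eta(v),z)$ does not depend on $\eta$. We denote this statement by $\chi[v,z]$.

\subsection{Cuts}
Suppose that $Nu$ is symmetric and $u$ is generic over $NA$. Say that a pair $(i,\chi)$ \emph{cuts} over $N$ if there are $u'\equiv_{NA}u$ and $z$ such that
\begin{itemize}
\item $(u,u')$ is a gallery for the one-letter word $i$, generic over $NAz$;
\item $Nuu'z$ is symmetric;
\item $\chi[u,z]$ holds and $\chi[u',z]$ fails.
\end{itemize}
In that case $Nz$ satisfies the same assumptions as $N$. Starting from $N_0$, go through all pairs $(i,\chi)$ in $\omega$ stages, considering each pair infinitely often. Whenever the current pair cuts, add a corresponding $z$ to the parameter set. Let $N_1$ be the union. Then $N_1u$ is symmetric and $u$ is generic over $N_1A$.

\begin{lemma}\label{lem:cuts}
If $(i,\chi)$ cuts at infinitely many stages, then $J_i$ is good.
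\end{lemma}
\begin{proof}
Let $u'(m)$ and $z(m)$, for $m\in\bN$, be the witnesses at those stages. Then $\chi[u'(m),z(j)]$ holds for $j<m$ and fails for $j=m$. By (S) we may assume that $N_1u$ together with all the $u'(m)$ is symmetric. Passing to a subsequence, we may assume that $\chi[u'(m),z(j)]$ has a constant truth value for $j>m$.

If that value is true, use the formulas $\neg\chi(x,z(j))$ as a new row. If it is false, use $\chi(x,z(j-1))\wedge\neg\chi(x,z(j))$, for $j\geq1$. In both cases $f_\eta(u'(m))$ realizes the path $(\eta,m)$. This point lies in $X_{J_i}(u)$, because $u'(m)$ and $u$ agree outside the $i$th coordinate.
\end{proof}

So we may assume that each pair cuts at only finitely many stages. A pair that cuts over $N_1$ cuts over all the earlier parameter sets, so no pair cuts over $N_1$. Applying this to each step of a gallery, we obtain:
\begin{itemize}
\item[(C)] Let $g$ be a gallery of realizations of $\tp(u/N_1A)$ which is generic over $N_1Az$, with $N_1gz$ symmetric. Then $\chi[g^-,z]\leftrightarrow\chi[g^+,z]$ for all $\chi$.
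\end{itemize}

\subsection{Typical formulas}
By (S), choose a $W$-gallery $g_0$ of realizations of $\tp(u/N_1A)$, generic over $N_1A$, with $N_1g_0$ symmetric. Apply Proposition~\ref{prop:mixing} to $g_0$ over $N_1A$, with $\mathcal F=\{f_\eta:\eta\in\bQ^r\}$. We obtain $G$ and $U$. Choose $v_0\in U$ generic over $N_1AGU$. The stated properties of $G$, $U$ and $v_0$ are type-definable and closed under reindexing. So by (S) we may assume that $N_1GUv_0$ is symmetric.

Put $N=N_1GU$, and call the realizations of $\tp(v_0/NA)$ \emph{faces}. Every face lies in $U$ and realizes $\tp(u/N_1A)$.

\begin{lemma}\label{lem:typical}
Let $v$ and $v'$ be faces, each generic over $NAz$, with $Nvv'z$ symmetric. Then $\chi[v,z]\leftrightarrow\chi[v',z]$ for all $\chi$.
\end{lemma}
\begin{proof}
Choose $(g,g')\in G_v\times G_{v'}$ uniformly at random. Say that the pair \emph{agrees} at $\eta$ if $\chi(f_\eta(g^+),z)\leftrightarrow\chi(f_\eta(g'^+),z)$. By Proposition~\ref{prop:mixing}(2), for each $\eta$ this has probability at least $\frac12$, up to an infinitesimal. So for each finite box of indices, at least one fifth of all pairs agree on at least one third of the box. Among these pairs there is one of dimension $2d_W$ over $NAvv'z$.

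By the theorem of Erd\H{o}s, we find such pairs which agree on arbitrarily large boxes. By (S) there is a pair of this dimension which agrees at every $\eta$ and for which $Ngg'z$ is symmetric. Each of $g$ and $g'$ is generic over $NAz$. Now apply (C) to both.
\end{proof}

Let $Nz$ be symmetric. By (D2) and (S) there is a face $v$, generic over $NAz$, with $Nvz$ symmetric. Call $\chi(x,z)$ \emph{typical} if $\chi[v,z]$ holds. By (S), any two such faces can be made jointly symmetric over $Nz$ without changing their types over $NAz$. So by Lemma~\ref{lem:typical} the choice of $v$ does not matter. Whether $\chi(x,z)$ is typical depends only on $\tp(z/NA)$.

\subsection{Traps}
A \emph{trap of length $s$} consists of a gallery $g$ of faces for the first $s$ letters of $W$, an internal function $h$, and a formula $\chi$, such that
\begin{itemize}
\item $g$ is generic over $NAh$, and $Ngh$ is symmetric;
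\item $\chi[g^+,h(g^-)]$ holds, but $\chi(x,h(g^-))$ is not typical.
\end{itemize}

\begin{lemma}\label{lem:traps}
There is a trap of length $0$, and there is none of length $\abs W$.
\end{lemma}
\begin{proof}
Let $v$ be a face and $i\in J$. Then $\psi[v,b_i(v)]$ holds. Take a face $v'$ generic over $NAv$, with $Nvv'$ symmetric. Then $v$ is generic over $N_0f_\eta(v')$, so $\psi[v',b_i(v)]$ fails by Lemma~\ref{lem:small}(2). Thus $(v,b_i,\psi)$ is a trap.

Suppose that $(g,h,\chi)$ is a trap of length $\abs W$. Apply Proposition~\ref{prop:mixing} to $g$ over $NAh$, obtaining $G'$ and $U'$. Fix $v\in U'$ and put $z=h(v)$, so $z\equiv_{NA}h(g^-)$. Choose $v'\in U'$ generic over $NAz$. Every $g'\in G'_v$ satisfies $\chi(f_\eta(g'^+),z)$ for all $\eta$. Hence, for any finite set of $\eta$, all but an infinitesimal proportion of the $g'\in G'_{v'}$ satisfy these formulas. Some such $g'$ is generic over $NAz$, and then so is the face $g'^+$. By (S), the formula $\chi(x,z)$ is typical, a contradiction.
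\end{proof}

\subsection{The new row}
We can now complete the proof of Proposition~\ref{prop:trade}. Let $(g,h,\chi)$ be a trap of the greatest possible length $s$. Then $s<\abs W$. Let $i$ be letter number $s+1$ of $W$. We show that $J_i$ is good.

Choose realizations $g^\sigma(l)$ of $\tp(g/NAh)$, for $\sigma\in\bN$ and $l\in\bQ$, as follows. For fixed $l$, the faces $g^\sigma(l)^+$ have a common value of $\rho_i$, and the $g^\sigma(l)$ are free over $NAh$ and that value. We call $(g^\sigma(l))_\sigma$ the row at $l$. Finite parts of distinct rows are to be free over $NAh$. These conditions are type-definable by (D3). So by successive applications of Ramsey's Theorem and (S), we may assume in addition that
\begin{itemize}
\item each row is indiscernible over $NAh$ and the other rows;
\item the sequence of rows is indiscernible over $NAh$;
\item $Nh$ together with all the rows is symmetric.
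\end{itemize}
Write $f_l$ for $f_{(l,\dots,l)}$, and define the following tuples from $M$:
\begin{align*}
p^\sigma(l)&=f_l(g^\sigma(l)^+), & z^\sigma(l)&=h(g^\sigma(l)^-),\\
b(l)&=\big(b_j(g^\sigma(l)^+)\big)_{j\in J_i}, & \ell(l)&=\big(b(l),y_1(l),\dots,y_r(l)\big).
\end{align*}
Here $b(l)$ does not depend on $\sigma$. Together these sequences form a configuration in the sense of Section~\ref{sec:ind}. The columns $b,y_1,\dots,y_r$ are independent, and $(\ell,p^0,p^1,\dots)$ satisfies condition (R) of Proposition~\ref{prop:move}. The next lemma gives condition (M).

\begin{lemma}\label{lem:M}
We have $z^\tau\not\perp p^\tau$, and $z^\tau\perp p^\sigma$ for $\sigma\neq\tau$.
\end{lemma}
\begin{proof}
The formula $\chi(p^\tau(l),z^\tau(l'))$ holds for $l=l'$. It fails for $l\neq l'$, because $\chi(x,z^\tau(l'))$ is not typical. This proves the first assertion.

Let $\sigma\neq\tau$. Take $l_1<\dots<l_m$ in a bounded open interval $\Omega'$, and distinct indices $l_1^*,\dots,l_m^*$ to the right of $\Omega'$. One at a time, replace the points $p^\sigma(l_j)$ by the points $f_{l_j}(g^\sigma(l_j^*)^+)$. We claim that this does not change the $\calL$-type of the $m$ points over the terms of $z^\tau$ indexed in $\Omega'$. The restriction of $z^\tau$ to $\Omega'$ is indiscernible over the new points. So the claim shows that $z^\tau$ is indiscernible over $p^\sigma$, and Lemma~\ref{lem:rules}(1) applies.

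Consider the $j$th replacement. Let $e$ list the other $m-1$ current points and finitely many of these terms of $z^\tau$. Then $e=h'(g^\tau(l_j)^-)$, where $h'$ is definable from $h$, from rows other than those at $l_j$ and $l_j^*$, and from the functions $f_{l_{j'}}$ with $j'\neq j$.

Let $A'$ be the restriction of $A$, in each direction, to a small interval around $l_j$ which contains no other $l_{j'}$. Identify this interval with $\bQ$. Then $A'\equiv_{Nv}A$ for every face $v$. So our definitions and results apply to $A'$ in place of $A$, and every face for $A$ is a face for $A'$. With respect to $A'$, the set consisting of $Nh'$ and all the rows is symmetric.

The gallery $g^\tau(l_j)$ followed by the face $g^\sigma(l_j)^+$ is a gallery for the first $s+1$ letters of $W$, and it is generic over $NA'h'$. There is no trap of length $s+1$. Hence $p^\sigma(l_j)$ satisfies exactly those $\calL$-formulas over $e$ which are typical with respect to $A'$. The same is true of its replacement, because $g^\sigma(l_j^*)^+$ is generic over $NA'e$. This proves the claim.
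\end{proof}

By Proposition~\ref{prop:move}, in a monster model of $T$ there is a column $D$ with $D\perp\ell$ and $D\not\perp p^0$. Let $\chi'$ and $c$ witness $p^0\not\perp D$. We assume that the sign is positive, the other case being symmetric. Choose $l_0<l_0'<l_1<l_1'<\cdots$ in $\Omega$. The formula
$$\chi'(x,D(l_j),c)\wedge\neg\chi'(x,D(l_j'),c)$$
holds of $p^0(l_m)$ exactly when $m=j$. Add these formulas, as a new row, to the pattern $(y_1,\dots,y_r)$ restricted to $\Omega$. Let $e$ list the parameters of the resulting $r+1$ rows.

The point $p^0(l_j)$ lies in $X_{J_i}(g^0(l_j)^+)$ and realizes the path $(l_j,\dots,l_j,j)$. By Lemma~\ref{lem:rules}, the columns $b,y_1,\dots,y_r,D$ restricted to $\Omega$ are mutually indiscernible over $c$. So we can move the indices of $b,y_1,\dots,y_r$ separately. It follows that $e$ is an ICT pattern of depth $r+1$ in $X_{J_i}(g^0(l)^+)$ for \emph{every} $l\in\Omega$.

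This property is a countable conjunction of $\calL$-formulas in $b(l)$ and $e$, so by saturation we may take $e$ in $M$. The faces $g^0(l)^+$ are realizations of $q$ which are free over $N_0$. By Lemma~\ref{lem:large} and (D2), there is $v\models q$, generic over $N_0e$, such that $e$ is an ICT pattern in $X_{J_i}(v)$. Thus $J_i$ is good. This proves Proposition~\ref{prop:trade}, and with it Theorem~\ref{thm:main}. \qed

\section{The VC Density Function, and $P$-adic Examples}\label{sec:app}

\noindent
We now deduce the remaining theorems of the introduction, and show that the error term in Theorem~\ref{thm:main} is needed.

\subsection{The VC density function}

\begin{proof}[Proof of Theorem~\ref{thm:function}]
Suppose that the home sort has an ICT pattern of depth $r$. Using it in each of $m$ variables, we get a finite set $\Delta$ of formulas with at least $s^{mr}$ complete $\Delta$-types over a set of $O(s)$ parameters, for every $s$. A finite set of formulas can be coded by a single formula without changing the dual VC~density \cite[Section~3.5]{ADHMS}. Hence $\vc^T(m)\geq mr$.

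Conversely, suppose $\dprk(T)=r<\infty$. Then $T$ is NIP. By subadditivity of dp-rank \cite{KOU}, the set of all $m$-tuples has dp-rank at most $mr$. So $\vc^T(m)\leq mr$ by Theorem~\ref{thm:main}.
\end{proof}

In particular, the finite values of $\vc^T$ are integers, although a single formula may have fractional density \cite[Section~4]{ADHMS}. Moreover, the conditions ``$\vc^T(1)=1$'', ``vc-minimal'' and ``dp-minimal'' compared in \cite[Section~5.3]{ADHMS} are all equivalent.

\subsection{Minimal theories}

\begin{proof}[Proof of Theorem~\ref{thm:padic}]
By Theorem~\ref{thm:function} it suffices to see that $T$ is dp-minimal. This is known for $\bQ_p$ and for VC-minimal and $C$-minimal theories; see \cite{DGL,Guide}. Let $T$ be $P$-minimal. By compactness, the instances of a given formula in one object variable are equivalent to instances of finitely many formulas of the field language. After thinning out its rows, an ICT pattern of depth~$2$ in $T$ would therefore give one in the theory of $\bQ_p$.
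\end{proof}

The theorem applies in particular to the subanalytic expansion of $\bQ_p$, and to the rigid analytic expansions of algebraically closed valued fields. The bound $\abs y$ is attained by the formula $x=y_1\vee\dots\vee x=y_m$.

\subsection{The error term}

\begin{example}\label{ex:sharp}
For each $j\geq3$ let $G_j$ be a finite $j$-regular graph of girth at least $j$. Subdivide every edge once, and let $G$ be the disjoint union of the resulting graphs. For each bound on the length of a cycle, only finitely many components of $G$ contain such a cycle. So $G$ is superflat, and its theory is therefore stable and dp-minimal (see \cite{Bobkov}). Let $B$ be the vertex set of $G_j$. The subdividing vertices realize $j\abs B/2$ distinct types over $B$ for the edge relation. Hence the number of types is not $O(\abs B)$.
\end{example}

The error term can be removed for weakly o-minimal theories \cite{ADHMS} and for algebraically closed valued fields \cite{BP}. Our method does not detect factors of size $\abs B^{o(1)}$, and so it does not decide the following.

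\begin{question}
In a $P$-minimal theory, is the number of $\ph(x;y)$-types over a finite set $B$ always $O(\abs B^{\abs x})$?
\end{question}

\end{document}
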